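# Gibbs measures and continuity of the phase transition for φ⁴ and other windable ferromagnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gunaratnam, Panagiotis, Panis and Severo classified the invariant Gibbs measures of the φ⁴ model on graphs of polynomial growth, and proved that its phase transition on $\mathbb Z^d$ is continuous for $d\ge3$. We extend the classification to all amenable transitive graphs, all summable interactions, and a class of single-site measures strictly larger than the Griffiths–Simon class. We also prove that the phase transition of the nearest-neighbour φ⁴ model on $\mathbb Z^2$ is continuous, which was their Open Problem 1.

## 1. Results

### Setting

Let $G$ be an infinite, connected, locally finite graph with vertex set $V$ and origin $o$, and let $\Gamma$ be a transitive group of automorphisms. The interaction $J_{xy}=J_{yx}\ge0$ is $\Gamma$-invariant, vanishes on the diagonal, and satisfies $|J|:=\sum_yJ_{oy}<\infty$. We assume that the edge set $E=\{xy:J_{xy}>0\}$ connects $V$. For $e=xy$, write $K_e=\beta J_{xy}$ and $\varphi_e=\varphi_x\varphi_y$.

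The single-site measure $\rho\ne\delta_0$ is an even probability measure on $\mathbb R$ with $\int e^{\lambda t^2}d\rho<\infty$ for all $\lambda$. For finite $\Lambda$, let $\langle\cdot\rangle^\eta_\Lambda$ be the probability measure proportional to
$$\exp\Big(\sum_{e\cap\Lambda\neq\emptyset}K_e\varphi_e\Big)\prod_{x\in\Lambda}d\rho(\varphi_x),\qquad \varphi=\eta\text{ outside }\Lambda .$$

Let $\mathcal G=\mathcal G(\beta)$ be the set of DLR measures $\nu$ with $\sup_x\nu(\varphi_x^2)<\infty$, and let $\mathcal G_\Gamma$ be its $\Gamma$-invariant part. By Lemma 6 below, $\mathcal G$ has a largest element $\mu^+$ and a smallest element $\mu^-$, and it contains the free limit $\mu^0$. Put $m^*(\beta)=\mu^+(\varphi_o)$ and $\beta_c=\inf\{\beta:m^*(\beta)>0\}$.

### Previous results

For the Ising model, Raoufi [R] proved on all amenable transitive graphs that $\mathcal G_\Gamma$ consists of the mixtures of $\mu^\pm$. This followed work of Bodineau [B] and of Aizenman, Duminil-Copin and Sidoravicius [ADS].

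The main theorem of [GPPS] is the same classification for φ⁴, when $G$ has polynomial growth of dimension $d$ and $J_{xy}\le C\,d_G(x,y)^{-d-\varepsilon}$. It gives $m^*(\beta_c)=0$ on $\mathbb Z^d$ for $d\geq3$. The closest later or related results are these.

- Panagiotis and Veitch [PV1] extended the regularity estimates to general graphs, leaving the classification on amenable graphs unproved.
- Sharpness of the transition is now known for general $\rho$ [PV2, GKPPS]. For general $\rho$, equality of the free and wired states is known only outside a countable set of $\beta$ [GKPPS].
- Van Engelenburg, Heeney and Lis [EHL] record continuity for φ⁴ only for $d\ge3$. They describe random currents outside the Griffiths–Simon class as out of reach.
- The Blume–Capel transition is continuous for some parameters and discontinuous for others [GKP]. Some hypothesis on $\rho$ is therefore needed.

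### New results

There are unique real numbers $c_{k,j}$ such that
$$Q_k(s,t):=\iint(s\varphi+t\varphi')^{2k}\,d\rho(\varphi)\,d\rho(\varphi')=\sum_{0\le 2j\le k}c_{k,j}\,(s^2+t^2)^{k-2j}(2st)^{2j}.\tag{1}$$
Call $\rho$ **windable** if all $c_{k,j}\ge0$, and all $c_{k,j}>0$ for $k$ at least some $k_0\geq1$. This is a strict form of a condition from approximate counting, due to McQuillan [M] (see also [HLZ]), applied to the moments of $\rho$.

**Theorem 1.** Let $G$ be amenable and $\rho$ windable. For every $\beta>0$,
$$\mathcal G_\Gamma(\beta)=\{\lambda\mu^++(1-\lambda)\mu^-:\lambda\in[0,1]\}.$$
In particular $\mu^0=\frac12(\mu^++\mu^-)$. If $\liminf_{x\to\infty}\mu^0(\varphi_o\varphi_x)=0$, then $|\mathcal G(\beta)|=1$.

We say that $\rho$ *satisfies GHS* if $\partial_{h_y}\partial_{h_z}\langle\varphi_x\rangle\le0$ in every finite system with nonnegative pair couplings and nonnegative fields $h$.

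**Theorem 2.** Consider the nearest-neighbour model on $\mathbb Z^d$ with $\rho$ windable. If $d\ge3$, or if $d=2$ and $\rho$ satisfies GHS, then $m^*(\beta_c)=0$ and $|\mathcal G(\beta_c)|=1$.

**Proposition 3.** The following measures are windable.

(a) Every $\rho$ for which $\int e^{zt}d\rho(t)$ has only imaginary zeros. This includes the Griffiths–Simon class [SG].

(b) $d\rho\propto e^{-\lambda t^6-gt^4-at^2}dt$, where $\lambda,g\ge0$, $\lambda+g>0$ and $a\in\mathbb R$.

(c) The Blume–Capel measure $p\delta_0+\frac{1-p}2(\delta_1+\delta_{-1})$ with $0\le p\le 2/3$.

The measures in (b) and (c) satisfy GHS [EMN]. **In particular, Theorem 2 applies to φ⁴ on $\mathbb Z^2$ for all $g>0$ and $a\in\mathbb R$.**

Family (c) lies outside (a) when $p>1/2$. For each $\lambda>0$, family (b) lies outside (a) for some $a$ [N2]. So both theorems go beyond the Griffiths–Simon class.

The tempered Gibbs measures of [GPPS] belong to $\mathcal G$ by their Proposition 2.2, so Theorem 1 contains their main theorem. No novelty is claimed for the Ising model or for the planar Blume–Capel model.

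We use without proof the FKG and Griffiths inequalities for even single-site measures, the basic properties of FK-Ising percolation, and the infrared bound. Section 6, which treats $d=2$, is independent of Sections 4 and 5.

## 2. Windable measures

We will use the identity
$$\tfrac12\big((s+t)^{2k}+(s-t)^{2k}\big)=\sum_j\binom k{2j}(s^2+t^2)^{k-2j}(2st)^{2j}.\tag{2}$$

### Proof of Proposition 3

(a) The entire function $f(x)=\int\cosh(t\sqrt x)\,d\rho(t)$ has positive Taylor coefficients and only negative zeros $-a_i$. Also $\log f(x)=o(x)$ as $x\to+\infty$. Hadamard's theorem gives $f(x)=e^{bx}\prod_i(1+x/a_i)e^{-x/a_i}$. Dividing the logarithm by $x$ and letting $x\to\infty$ gives $b=\sum_i1/a_i$. So $f(x)=\prod_i(1+x/a_i)$, with infinitely many factors. Hence
$$\sum_k\frac{Q_k(s,t)}{(2k)!}=f(s^2)f(t^2)=\prod_i\Big(1+\frac{s^2+t^2}{a_i}+\frac{(2st)^2}{4a_i^2}\Big),$$
and every $c_{k,j}$ is positive.

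(b) In polar coordinates, the density of $\rho\otimes\rho$ is a radial function times $\exp\big(\frac14(3\lambda r^2+2g)r^4y^2\big)$, where $y=\sin2\theta$. Therefore
$$\sum_jc_{k,j}\sin^{2j}2\alpha=Q_k(\cos\alpha,\sin\alpha)=\sum_{l\ge0}b_l\int_0^{2\pi}\cos^{2k}(\theta-\alpha)\,y^{2l}\,d\theta$$
with summable $b_l>0$.

Up to a positive constant, convolution with $\cos^{2k}$ multiplies $e^{2im\theta}$ by $\binom{2k}{k+m}/\binom{2k}k=\prod_{L>k}(1-m^2/L^2)$. It therefore acts on polynomials in $y$ as $\lim_{M\to\infty}T_{k+1}\cdots T_M$, where $T_L=1+\partial_\theta^2/(4L^2)$. We have
$$T_L\,y^p=(1-p^2/L^2)\,y^p+p(p-1)L^{-2}y^{p-2}.$$
So $T_L$ sends polynomials of degree at most $L$ with nonnegative coefficients to such polynomials of degree at most $L-1$. Taking $M\ge2l$, we see that the image of $y^{2l}$ has nonnegative coefficients. If $2l\le k$, its coefficient of $y^{2l}$ is $\prod_{L>k}(1-4l^2/L^2)>0$. Thus every $c_{k,j}$ is positive.

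(c) The cases $k\le1$ are clear. For $k\ge2$, identity (2) and Waring's formula for $s^{2k}+t^{2k}$ give
$$c_{k,j}=(1-p)\Big[(1-p)\binom k{2j}+p\,(-\tfrac14)^jN_{k,j}\Big].$$
Here $N_{k,j}=\frac k{k-j}\binom{k-j}j$ counts the $j$-edge matchings of a $k$-cycle. It is at most $\binom k{2j}$ if $2j<k$, and equals $2$ if $2j=k$. Since $1-p\ge p/2$, all $c_{k,j}$ are nonnegative, and they are positive for $k\geq3$. ∎

### Tangles and switching

Let $u_r=\int t^rd\rho$. A *tangle* on a finite set is a partition into blocks of even size, each marked "even" or "odd". A red/blue colouring is *compatible* with the tangle if the number of red elements in each block has the marked parity. The tangles of [GPPS] are those with no odd marks.

**Lemma 4.** Let $\rho$ be windable. On a set of size $2k$ there are permutation-invariant weights $\theta(\tau)\ge0$ such that, for every colouring with $r$ red elements,
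$$\sum_{\tau\text{ compatible}}\theta(\tau)=u_ru_{2k-r}.\tag{3}$$
We may require either of the following:

1. $\theta$ is supported on pairings;
2. for $k\ge k_0$, the tangle with a single block, marked even, has positive weight.

*Proof.* By permutation invariance, (3) is equivalent to equality of the sums of its two sides against $s^rt^{2k-r}$ over all colourings. The right side gives $Q_k$. A pairing with $2j$ odd marks contributes $(s^2+t^2)^{k-2j}(2st)^{2j}$. Spreading the weight $c_{k,j}$ uniformly over such pairings gives option 1. The single even block contributes (2). For option 2, first subtract a small multiple of (2) from (1). ∎

For finitely supported $A\in\mathbb N^V$, put $\varphi^A=\prod_x\varphi_x^{A_x}$ and $|A|=\sum_xA_x$. For a current $n\in\mathbb N^E$, put $(\deg n)_x=\sum_{e\ni x}n_e$. In a finite system, expanding the exponential gives
$$\int\varphi^Ae^{\sum K_e\varphi_e}\prod d\rho=\sum_nw^A(n),\qquad w^A(n)=\prod_e\frac{K_e^{n_e}}{n_e!}\prod_xu_{A_x+(\deg n)_x}.$$

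Let $S$ be a finite family of labelled *stubs*, that is, half-edges attached to sites. A *configuration* consists of:

- $n_e$ numbered parallel edges over each $e\in E$;
- a tangle $\tau_x$ on the half-edges at each site $x$, stubs included;
- a compatible colouring in which the two halves of each edge agree.

Its weight is
$$\prod_e\frac{K_e^{n_e}}{n_e!}\prod_x\theta(\tau_x).\tag{4}$$
Fix the stub colours, with $A_x$ red and $B_x$ blue stubs at $x$. By (3), the configurations with red current $n^1$ and blue current $n^2$ have total weight $w^A(n^1)w^B(n^2)$.

Let $H$ be the multigraph whose vertices are the blocks, each edge joining the blocks that contain its halves. A *switching set* is a finite set of half-edges that meets every block evenly and contains both halves or neither half of every edge. **Exchanging the colours on a switching set preserves compatibility and the weight (4).**

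**Lemma 5.** Let $\rho$ be windable and $\Lambda$ finite.

(a) $\langle\varphi_{x_1}\cdots\varphi_{x_{2k}}\rangle^0_\Lambda\le(2k-1)!!\,\big(\max_{i\ne j}\langle\varphi_{x_i}\varphi_{x_j}\rangle_\Lambda^0\big)^k$.

(b) For $\eta\ge0$ and $x\in\Lambda$, the function $z\mapsto\langle\varphi_x\rangle_\Lambda^{z\eta}$ is holomorphic with nonnegative real part on $\{|\arg z|<\pi/4\}$.

Part (a) is a form of Newman's Gaussian inequality [N1]. For φ⁴, both parts are classical.

*Proof.* Use option 1 of Lemma 4, so that $H$ consists of cycles and of paths ending in stubs.

(a) Place red stubs at $x_1,\dots,x_{2k}$. The path from the first stub ends at some $j$-th stub, and switching that path is injective. Hence
$$\Big\langle\prod_i\varphi_{x_i}\Big\rangle\le\sum_{j\geq2}\langle\varphi_{x_1}\varphi_{x_j}\rangle\Big\langle\prod_{i\ne1,j}\varphi_{x_i}\Big\rangle.$$
Now iterate.

(b) The boundary condition produces a field $zh$ with $h\ge0$. Write the function as $N(z)/Z(z)$, where $Z$ is the partition function. Expand the field terms in $Z(s)Z(t)$ as well. This adds $l_y$ stubs at each site $y$, with weight $h_y^{l_y}/l_y!$, a factor $s$ per red stub and a factor $t$ per blue stub. The series converges absolutely.

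Now sum over colourings. A cycle contributes $0$ or $2$, and a path contributes $s^2+t^2$ or $2st$. In $N(s)Z(t)$ there is one further path, starting from a red stub at $x$, and it contributes $s$ or $t$. For $s=z$ and $t=\bar z$, both $s^2+t^2$ and $2st$ are positive. Thus $|Z(z)|^2\ge1$ and $\operatorname{Re}\big(N(z)\overline{Z(z)}\big)\ge0$. ∎

## 3. Gibbs measures

This section uses neither windability nor amenability. The moment estimate is in the spirit of [BH]. We write $\Lambda_j\to V$ if each site lies in all but finitely many $\Lambda_j$.

**Lemma 6.**

(a) Let $\Lambda_j\to V$ and $\beta_j\to\beta$. Let $\eta^j$ be random boundary conditions with $\sup_{j,y}\mathbb E(\eta^j_y)^2<\infty$. Then the measures $\mathbb E\langle\cdot\rangle^{\eta^j}_{\Lambda_j,\beta_j}$ have uniformly bounded second moments, and their limit points lie in $\mathcal G(\beta)$. If $\sup_{j,y}\mathbb Ee^{\lambda(\eta_y^j)^2}<\infty$, the same holds for the spins.

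(b) For every $\lambda$, $\sup_{\nu\in\mathcal G,\,x}\nu(e^{\lambda\varphi_x^2})<\infty$, locally uniformly in $\beta$.

(c) $\mathcal G$ has a stochastically largest element $\mu^+$. It is $\Gamma$-invariant, extremal and tail trivial. Moreover, $|\mathcal G|=1$ if and only if $m^*=0$.

(d) As $\Lambda\uparrow V$, the moments of $\langle\cdot\rangle^0_\Lambda$ increase to those of a measure $\mu^0\in\mathcal G_\Gamma$.

*Proof.* Put $p_{xy}=J_{xy}/|J|$. Given the other spins, $\varphi_x$ has density at most $e^{ht}$ with respect to $\rho$, where $h^2\le\beta^2|J|^2\sum_yp_{xy}\varphi_y^2$. Since $ht\le\epsilon h^2+t^2/(4\epsilon)$, the conditional mean of $e^{\lambda\varphi_x^2}$ is at most $C\exp\big(\frac\lambda2\sum_yp_{xy}\varphi_y^2\big)$.

By Hölder's inequality, $b_x=\lambda^{-1}\log\langle e^{\lambda\varphi_x^2}\rangle_\Lambda^\eta$ satisfies $b_x\le C_\lambda+\frac12\sum_yp_{xy}b_y$ for $x\in\Lambda$. Iterating gives
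$$b_x\le2C_\lambda+\mathbf E_x\big[2^{-T}\eta_{X_T}^2\big],\tag{5}$$
where $X$ is the random walk with kernel $p$ and $T$ is its exit time from $\Lambda$.

The moment bounds in (a) follow from (5) and Jensen's inequality. The DLR equations pass to the limit because the fields $\sum_yJ_{xy}\varphi_y$ are uniformly approximated in $L^1$ by finite sums.

For (b), take $\eta\sim\nu$. The last term of (5) tends to $0$ in $L^1$ as $\Lambda\uparrow V$. So $\nu(e^{\lambda\varphi_x^2}\wedge R)\le e^{2\lambda C_\lambda}$ for every $R$.

By (a) and (b), $\mathcal G$ is nonempty and compact. Given $\nu,\nu'\in\mathcal G$, use the boundary condition $|\eta|\vee|\eta'|$ with $(\eta,\eta')\sim\nu\otimes\nu'$. By FKG, any limit point dominates both $\nu$ and $\nu'$. A compact directed set has a largest element $\mu^+$, which is necessarily invariant and extremal. It is tail trivial because conditioning on tail events preserves $\mathcal G$. Its spin flip $\mu^-$ is the smallest element. Stochastically ordered measures with equal means coincide, which completes (c).

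Part (d) follows from (a) and Griffiths' inequalities. ∎

Taking $\nu'=\mu^+$ in this construction shows that $\mu^+$ is a limit of mixtures of measures with nonnegative boundary conditions, with all the bounds in (a).

The next lemma is a variant of Ginibre's inequality [G].

**Lemma 7.** Let $\nu\in\mathcal G$ and $(\varphi,\varphi')\sim\mu^+\otimes\nu$. Let $P$ be a polynomial with nonnegative coefficients in the variables $\varphi_x\pm\varphi'_x$. Let $\Psi\ge0$ be a polynomial function of the products $\varphi_x\varphi_x'$. Then $\mathbb E[P\Psi]\ge0$.

*Proof.* First consider $\langle\cdot\rangle^\xi_\Lambda\otimes\langle\cdot\rangle_\Lambda^\eta$ with $\xi\ge|\eta|$. The exponent has nonnegative coefficients in the variables $\varphi_x\pm\varphi_x'$. Both $\Psi$ and the product of the single-site measures are invariant under a sign change of any one of these variables. Expanding the exponential therefore gives the inequality.

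Now average over $\eta\sim\nu$ and $\xi=|\eta|\vee|\eta'|$, with $\eta'\sim\mu^+$, and take a limit point as $\Lambda\uparrow V$. Its marginals are $\mu^+$ and $\nu$. Reweight it by a continuous local function $\psi(\varphi')\in[1,2]$. The new first marginal lies in $\mathcal G$ by Lemma 6(a) and is at most $2\mu^+$, so it equals $\mu^+$ by extremality. Hence the limit is $\mu^+\otimes\nu$. ∎

Take $P=\varphi_e-\varphi_e'$, or take $\nu=\mu^+$ and $P=(\varphi^A-\varphi'^A)(\varphi^B-\varphi'^B)$. This gives
$$\nu(\varphi_e)\le\mu^+(\varphi_e),\qquad\mu^+(\varphi^A)\ge(m^*)^{|A|}.\tag{6}$$

## 4. The free and plus states have the same energy

**Proposition 8.** If $G$ is amenable and $\rho$ is windable, then $\mu^0(\varphi_e)=\mu^+(\varphi_e)$ for every $e\in E$.

As in [ADS, R, GPPS], we study the ends of a sum of two currents; see also [HK] for the Ising model. We handle the two-ended case by a different argument.

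### Step 1: currents in infinite volume

For $\nu\in\{\mu^+,\mu^0\}$, finite $F\subset E$ and $m\in\mathbb N^F$, set
$$N^A(n=m\text{ on }F)=\prod_{e\in F}\frac{K_e^{m_e}}{m_e!}\;\nu\Big(\varphi^{A+\deg m}\,e^{-\sum_{e\in F}K_e\varphi_e}\Big).\tag{7}$$
These numbers are nonnegative, by Griffiths' first inequality in finite volume with the couplings in $F$ removed. They are consistent in $F$. So they define a measure $N^A$ on $\mathbb N^E$ of mass $\nu(\varphi^A)$. We write $N_+^A$ and $N^A_0$ for the two choices of $\nu$.

Directly from (7), for $e=xy$ and $f\ge0$,
$$N^A\big[n_e\,f(n-1_e)\big]=K_e\,N^{A+\delta_x+\delta_y}[f].\tag{8}$$
In particular, all degrees are finite almost everywhere.

By dominated convergence, (7) remains valid when $F$ also contains all edges at a site $x$ and $m$ has finite support. The DLR equation at $x$ then shows that (7) equals $u_{A_x+(\deg m)_x}$ times a quantity independent of $A_x$. Hence $A+\deg n$ is even $N^A$-almost everywhere, and
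$$\frac{dN^{A+2\delta_x}}{dN^A}(n)=\frac{u_{A_x+(\deg n)_x+2}}{u_{A_x+(\deg n)_x}}.\tag{9}$$

Let $l\in\mathbb Z^E$ have finite support, and let $A+A'+\deg l$ be even at every site. Then, on $\{n+l\ge0\}$, the shift $n\mapsto n+l$ from $N^A$ to $N^{A'}$ has density $w^{A'}(n+l)/w^A(n)$, understood as a finite product. To see this, use (8) to remove $l^-$ from $n$ and $l^+$ from $n+l$. Then compare the resulting sources by (9).

### Step 2: configurations in infinite volume

Fix weights $\theta$ as in option 2 of Lemma 4. For each colouring of the stubs $S$, with red part $A$ and blue part $B$, do the following.

1. Take $(n^1,n^2)$ from $N_+^A\otimes N_0^B$.
2. Put $n^1_e+n_e^2$ edges over $e$. Colour a uniformly chosen set of $n_e^1$ of them red, and the others blue.
3. Choose compatible tangles independently at each site, with probabilities proportional to $\theta$.

Let $M^S$ be the sum of these measures over the colourings of $S$. Then $M=M^\emptyset$ is a $\Gamma$-invariant probability measure.

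By Step 1, changing finitely many coordinates changes these measures by the ratio of the weights (4). We use three instances of this.

*Switching.* For finite $W\subset E$, let $\mathrm{Sw}(W)$ be the event that some switching set contains all edges over $W$. Choose that set as a function of the uncoloured configuration. Switching it is an $M^S$-preserving involution of $\mathrm{Sw}(W)$ that exchanges $n^1$ and $n^2$ on $W$.

*Cutting.* Let $e\neq f$. Cut one edge over $e$ and one over $f$, so that their halves form a family $S$ of four stubs. Summed over the choices of the two edges, this carries $M$ to a restriction of $K_eK_fM^S$.

*Merging.* Let $U\subset V$ be finite and $E$-connected, with $|U|\ge2$. Add $2k_0$ red edges over each edge of a spanning tree of $U$, and replace each tangle over $U$ by the single even block. The weight ratio is positive, so the image of $M$ is absolutely continuous with respect to $M$.

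### Step 3: almost surely $H$ has at most one infinite component, with at most two ends

This is the argument of Burton and Keane [BK]. Call $U$ a *furcation* if the blocks over $U$ form a connected set whose removal leaves at least three infinite components adjacent to it.

Suppose that, with positive probability, the components of $H$ have at least three ends in total. By merging, some fixed $U$ is a furcation with positive probability. Let $\Lambda$ run through a Følner sequence. Then $\Lambda$ contains at least $c|\Lambda|$ disjoint translates of $U$.

The number of furcations among these translates is at most the number of edges of $H$ leaving $\Lambda$. Indeed, contract each furcation, treat the outgoing edges as leaves, take a spanning forest, and prune all other leaves. Every furcation keeps degree at least three.

By (8), the mean number of outgoing edges is at most $C\sum_{x\in\Lambda,y\notin\Lambda}J_{xy}$. This is $o(|\Lambda|)$ because $J$ is summable, which is a contradiction.

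It remains to exclude exactly two infinite components. This event is invariant. Approximating it by local events translated far away shows that it agrees almost surely with an event unaffected by finite changes. So merging preserves it almost surely. But merging on a large $U$ joins the two components. The event therefore has probability zero.

### Step 4: finding switching sets

Let $\mathcal C$ be the infinite component, if there is one. When $\mathcal C$ has two ends, a *separator* is a finite connected set $T\subset\mathcal C$ such that $\mathcal C\setminus T$ has exactly two components, both infinite. We call these its *sides*. Every finite subset of $\mathcal C$ lies in a separator.

All degrees in $H$ are even. So the parity of the number of edges from $T$ to a side depends neither on the side nor on $T$. Let $\mathrm{Odd}$ be the event that $\mathcal C$ has two ends and this parity is odd. We claim the following.

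(i) Outside $\mathrm{Odd}$, the event $\mathrm{Sw}(W)$ holds.

(ii) On $\mathrm{Odd}$, let $T$ be a separator containing the endpoints of all edges of $\mathcal C$ over $W$. Cutting one edge inside each side of $T$ gives a configuration in $\mathrm{Sw}(W)$.

For (i), also choose a finite set $T$ containing these endpoints. Take a separator if $\mathcal C$ has two ends, a set with $\mathcal C\setminus T$ connected if it has one end, and $T=\emptyset$ if there is no $\mathcal C$.

In both cases, start with the edges meeting $T$, together with all finite components that have an edge over $W$. Only vertices of $\mathcal C\setminus T$ can have odd degree in this edge set. In case (i), each component of $\mathcal C\setminus T$ contains an even number of such vertices. Join them in pairs by paths in that component, and add the paths modulo 2. In case (ii), each side contains an odd number of them. Adjoin the midpoint of the edge to be cut, and do the same. This proves the claim.

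### Step 5: conclusion

Suppose that $a:=\mu^+(\varphi_{e_0})$ exceeds $\mu^0(\varphi_{e_0})$ by $\Delta>0$. For a finite set $W$ of translates of $e_0$, put
$$Y_W(n)=\frac1{K_{e_0}|W|}\sum_{e\in W}n_e,\qquad X_W=\frac1{|W|}\sum_{e\in W}\varphi_e .$$
Call a current *low on $W$* if $Y_W\le a-\Delta/2$. By (8),
$$N_+^A\big[(Y_W-a)^2\big]=\mu^+\Big(\varphi^A\Big[(X_W-a)^2+\frac{X_W}{K_{e_0}|W|}\Big]\Big).$$

Tail triviality gives $X_W\to a$ in $L^2(\mu^+)$ as $|W|\to\infty$, and $X_W$ is bounded in every $L^p$. So the right side tends to $0$ uniformly over $|A|\le4$. By Chebyshev's inequality and switching, there are $\epsilon_W\to0$, depending only on $|W|$, such that
$$M^S\big(\mathrm{Sw}(W),\ n^2\text{ low on }W\big)\le M^S(n^1\text{ low on }W)\le\epsilon_W\qquad(|S|\le4).\tag{10}$$

On the other hand, $Y_W(n^2)\ge0$ has mean $a-\Delta$ under $M$. By Markov's inequality, $n^2$ is low on $W$ with probability at least $3c$, where $c=\Delta/(6a)$.

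Choose a finite $F\subset E$ with $M(\mathrm{Odd},\ \mathcal C\text{ has no edge over }F)\le c$. Neither $c$ nor $F$ depends on $W$. By (i) and (10), for large $|W|$ the event
$$\mathcal B=\{\mathrm{Odd},\ n^2\text{ is low on }W,\ \mathcal C\text{ has an edge over }F\}$$
has probability at least $c$.

Fix such a $W$. Choose a ball $D$ containing $W\cup F$, so large that the following fails with probability at most $c^3/12$: on $\mathrm{Odd}$, some separator lying over $D$ contains the endpoints of all edges of $\mathcal C$ over $W\cup F$.

Take $L\ge6/c^3$ disjoint translates $\gamma_iD$. Since $M\big[(\sum_i1_{\gamma_i\mathcal B})^3\big]\ge(Lc)^3$, three of the events $\gamma_i\mathcal B$ occur together with probability at least $c^3/2$. With probability at least $c^3/4$, they occur and the three corresponding separators exist. These separators are disjoint.

Name the two ends left and right. If $T'$ lies to the right of a disjoint separator $T$, then $T$ lies to the left of $T'$. So one of any three disjoint separators has the other two on opposite sides. After relabelling, the second separator is the middle one with probability at least $c^3/12$.

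On this event, cut an edge of $\mathcal C$ over $\gamma_1F$ and one over $\gamma_3F$. By (ii), the result lies in $\mathrm{Sw}(\gamma_2W)$, and $n^2$ is still low on $\gamma_2W$. Cutting and (10) give
$$\frac{c^3}{12}\le\Big(\sum_{e\in F}K_e\Big)^2\epsilon_W .$$
This is false for large $|W|$. Together with (6), this proves Proposition 8. ∎

## 5. Proof of Theorem 1, and of Theorem 2 for $d\geq3$

The reduction to Proposition 8 follows an idea of Lebowitz [L]. By Lemma 6(c), we may assume $m^*>0$. Let $\nu\in\mathcal G_\Gamma$.

**The energy of $\nu$.** Let $\Lambda$ run through a Følner sequence, and put
$$U=\sum_{e\subset\Lambda}K_e\varphi_e,\qquad R=\sum_{x\in\Lambda,\,y\notin\Lambda}K_{xy}\varphi_x\varphi_y .$$
Given the outside spins, $\nu$ has density at most $e^R$ with respect to $\langle\cdot\rangle^0_\Lambda$. By the inequalities of Jensen and Griffiths, for $0<\epsilon<1$,
$$-\epsilon\nu(U)-\nu(R)\le\log\nu(e^{-\epsilon U-R})\le\log\langle e^{-\epsilon U}\rangle^0_{\Lambda,\beta}\le-\epsilon\langle U\rangle^0_{\Lambda,(1-\epsilon)\beta}.$$

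We have $\nu(R)=o(|\Lambda|)$. Divide by $\epsilon|\Lambda|$ and use monotonicity in the volume. For every ball $B$ around $o$, this gives
$$\sum_yJ_{oy}\,\nu(\varphi_o\varphi_y)\ge\sum_{y\in B}J_{oy}\langle\varphi_o\varphi_y\rangle^0_{B,(1-\epsilon)\beta}.$$
Let $\epsilon\to0$ and then $B\uparrow V$. Proposition 8 and (6) now give $\nu(\varphi_e)=\mu^+(\varphi_e)$ for all $e\in E$.

**Long distances.** By Lemma 7, $\mathbb E\big[(\varphi_e-\varphi_e')(1+\lambda\varphi^A\varphi'^A)^2\big]\ge0$ for all real $\lambda$. The constant term vanishes, so the linear term vanishes too. Thus $r(A)=\nu(\varphi^A)/\mu^+(\varphi^A)$, which is well defined by (6), satisfies
$$r(A+\delta_x+\delta_y)=r(A)\qquad(xy\in E).$$

Suppose that $x$ and $y$ are joined by an $E$-walk of odd length. Starting from $A=0$, add its odd-numbered edges and then remove its even-numbered edges. This gives $r(\delta_x+\delta_y)=1$, so
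$$\nu(\varphi_x\varphi_y)=\mu^+(\varphi_x\varphi_y)\ge(m^*)^2.\tag{11}$$

**Identification of $\nu$.** Let $m_x$ be the conditional mean of $\varphi_x$ given the tail $\sigma$-algebra. Conditioning on tail events preserves $\mathcal G$, so $|m_x|\le m^*$. By backward martingale convergence, $\nu(\varphi_x\varphi_y)-\nu(m_xm_y)\to0$ as $y\to\infty$.

By transitivity, infinitely many sites $y$ are joined to $x$ by odd walks. Letting $y\to\infty$ among them, (11) forces $|m_x|=m^*$ and $\|m_x-m_y\|_2\to0$. Hence $m_x=m_{x'}$ whenever $x$ and $x'$ are joined by an even walk. In particular, all these $m_y$ coincide, so they equal $m_x$.

Thus $m_x=m\in\{\pm m^*\}$ does not depend on $x$. Conditioned on $m=m^*$, the measure $\nu$ is dominated by $\mu^+$ and has the same means, so it equals $\mu^+$. The same holds for $\mu^-$. Hence $\nu$ is a mixture of $\mu^+$ and $\mu^-$.

In particular $\mu^0=\frac12(\mu^++\mu^-)$, and $\mu^0(\varphi_o\varphi_x)\ge(m^*)^2$ for all $x$. With Lemma 6(c), this gives the uniqueness criterion. Theorem 1 is proved. ∎

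**Theorem 2 for $d\ge3$.** It is known that $0<\beta_c<\infty$ for $d\ge2$ [PV2]. For $\beta<\beta_c$, the torus measures converge to the unique Gibbs measure $\mu_\beta$, because the moment estimate of Lemma 6 also holds on tori.

By the infrared bound [FSS], the spectral measure of $\mu_\beta(\varphi_0\varphi_x)$ is at most $C\,dp/(\beta|p|^2)$ away from $p=0$. It has no atom at $0$, by tail triviality. So the average $\bar\varphi_k$ over a box of side $k$ satisfies $\mu_\beta(\bar\varphi_k^2)\le\epsilon_k/\beta$, where $\epsilon_k\to0$ does not depend on $\beta$.

A limit point $\nu\in\mathcal G_\Gamma(\beta_c)$ as $\beta\uparrow\beta_c$ inherits this bound. Theorem 1 and (6) give $\nu(\bar\varphi_k^2)\ge m^*(\beta_c)^2$. Hence $m^*(\beta_c)=0$. ∎

## 6. The square lattice

Let $J=1$ on nearest-neighbour pairs of $\mathbb Z^2$, and let $\rho$ be windable and satisfy GHS. **Assume $m^*=m^*(\beta)>0$.** We show that $m^*(\beta')>0$ for some $\beta'<\beta$. This is impossible at $\beta=\beta_c$, so Theorem 2 follows.

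The main idea is that one open circuit orders all the spins inside it. By the Gaussian inequality, some two-point function is then at least a small power of the circuit probability. These two-point connections build a circuit at the next scale. Renormalisation of circuit probabilities was used in [DST], and [GKP] combined crossing estimates with zero-free regions.

### Weak positive boundary conditions select $\mu^+$

Let $\partial D$ denote the outer vertex boundary of $D$.

**Lemma 9.** Let $D_j\to\mathbb Z^2$ be finite sets. Let $\eta^j\ge0$ be random boundary conditions on $\partial D_j$ with
$$\sup_{j,z}\mathbb E(\eta_z^j)^2<\infty,\qquad\lim_{\delta\to0}\sup_{j,z}\mathbb P(\eta^j_z<\delta)=0.$$
Then $\mathbb E\langle\cdot\rangle^{\eta^j}_{D_j}\to\mu^+$.

Analytic continuation in a boundary field is classical for the Ising model [FP]. For φ⁴ in boxes, a related statement appears in [GPPS2].

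*Proof.* Fix $x$ and put $m_j(\eta)=\langle\varphi_x\rangle^\eta_{D_j}$. By Lemma 6, it suffices to show $\liminf_j\mathbb E\,m_j(\eta^j)\ge m^*$. The function $m_j$ is increasing and vanishes at $0$. By GHS, all its second derivatives are nonpositive on $\{\eta\ge0\}$.

*Constant boundary conditions.* Put $f_j(b)=m_j(b\mathbf 1)$ for $b>0$. Lemma 6 gives $\limsup_jf_j(b)\le m^*$. Let $\epsilon(b)=\mu^+\big((|\varphi_0|-b)_+\big)$, which is $O(e^{-\lambda b^2})$ for every $\lambda$. The DLR equation and concavity in nonnegative directions give
$$m^*\le\mu^+\big(m_j(|\varphi|\vee b)\big)\le f_j(b)+\epsilon(b)f_j'(b)\le f_j(b)\big(1+\epsilon(b)/b\big).$$

By Lemma 5(b), the functions $(m^*-f_j)/(m^*+f_j)$ are holomorphic and bounded by $1$ on $\{|\arg z|<\pi/4\}$. By the bounds above, any subsequential limit $g$ satisfies $0\le g(b)\le\epsilon(b)/b$.

For $\lambda>0$, consider $e^{\lambda w}g(\sqrt{1+w})$ on $\operatorname{Re}w\ge0$. It has exponential type, is bounded on the positive axis, and is bounded by $1$ on the imaginary axis. Apply the Phragmén–Lindelöf principle in the two quadrants and then in the half-plane. It shows that the function is bounded by $1$. Letting $\lambda\to\infty$ gives $g\equiv0$. Thus $f_j(\delta)\to m^*$ for every $\delta>0$.

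*Random boundary conditions.* Enumerate $\partial D_j$ as $z_1,z_2,\dots$, and put
$$d_i=m_j(\delta1_{\{z_1,\dots,z_i\}})-m_j(\delta1_{\{z_1,\dots,z_{i-1}\}})\ge0 .$$
GHS gives $m_j(\delta1_S)\ge\sum_{i:z_i\in S}d_i$ for every $S\subset\partial D_j$. Taking $S=\{z:\eta^j_z\ge\delta\}$, we get
$$\mathbb E\,m_j(\eta^j)\ge\big(1-\max_z\mathbb P(\eta_z^j<\delta)\big)f_j(\delta).$$
Let $j\to\infty$ and then $\delta\to0$. ∎

### The random-cluster representation

Sample $\varphi$ from $\langle\cdot\rangle_\Lambda^0$. Then open each edge $e\subset\Lambda$ independently with probability $1-e^{-2\beta(\varphi_e)_+}$. Call the edge configuration $\omega$ and the joint law $P_\Lambda$, and put $a=|\varphi|$.

Given $a$, the configuration $\omega$ is FK-Ising with couplings $\beta a_xa_y$. Given $(a,\omega)$, the clusters carry independent uniform signs. We need three further properties (compare [GPPS2, GKPPS]).

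**(F1)** $\omega$ is positively associated.

**(F2)** Let $\Lambda'\subset\Lambda$. Under $P_\Lambda$, given the edges with no endpoint in $\Lambda'$, the edges inside $\Lambda'$ dominate $P_{\Lambda'}$.

**(F3)** Uniformly in $\Lambda$, $\omega$ and $x$, we have $\mathbb E[a_x^2\mid\omega]\le C$. If $x$ meets an open edge, then $P_\Lambda(a_x<\delta\mid\omega)\to0$ as $\delta\to0$, with the same uniformity.

*Proof.* The density of $a$ with respect to product measure is proportional to the Ising partition function $Z(a)$. Griffiths' inequalities give $\partial_{a_x}\partial_{a_y}\log Z\ge0$, so $a$ is positively associated. FK-Ising is positively associated and increasing in its couplings. This gives (F1).

For (F2), condition also on $a$ outside $\Lambda'$. This adds boundary vertices and wirings to the Ising model on $\Lambda'$. By Griffiths' inequalities, it multiplies $Z(a)$ by an increasing function of $a$. So it increases $a$, and it increases $\omega$ given $a$.

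For (F3), note that a closed edge has weight $e^{-\beta a_xa_y}$ and an open edge has weight $2\sinh(\beta a_xa_y)$. Let $j$ be the number of open edges at $x$, let $b=\sum_{y\sim x}a_y$, and let $\tilde\rho$ be the law of $|t|$ under $\rho$. Given $\omega$ and the other $a_y$, the density of $a_x$ with respect to $\tilde\rho$ is proportional to $t^je^{\psi(t)}$, where $|\psi(t)|\le\beta tb\le t^2+\beta^2b^2$. So the conditional law is at most
$$Ce^{2\beta^2b^2}\,t^je^{t^2}\,d\tilde\rho(t).\tag{12}$$

Apply Jensen's inequality to $e^{64\beta^2a_x^2}$. This bounds the conditional mean of $a_x^2$ by $C+\frac18\sum_{y\sim x}a_y^2$. Averaging given $\omega$ and maximising over $x$ proves the first claim. The second follows from (12) with $j\ge1$ and the resulting tightness of $b$. ∎

Let $B_r(z)$ be the Euclidean ball in $\mathbb Z^2$, and put $B_r=B_r(0)$ and $R_n=B_{6n}\setminus B_{2n}$. Let $\mathcal C_n$ be the event that an open circuit in $R_n$ surrounds the origin. Put $\pi_n=P_{R_n}(\mathcal C_n)>0$.

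Under $P_{B_{6n}}$, condition on the outermost such circuit being $\gamma$. Let $D\supset B_{2n}$ be the set of sites strictly inside $\gamma$, and let $\sigma$ be the common sign on $\gamma$. The conditioning involves no edge meeting $D$, and $\partial D\subset\gamma$. Hence:

**(∗)** On $D$, the field $\sigma\varphi$ has law $\mathbb E\langle\cdot\rangle_D^\eta$, where $\eta=a|_{\partial D}$. By (F3), $\eta$ satisfies the hypotheses of Lemma 9 uniformly in $n$ and $\gamma$.

### Step 1: circuits have probability bounded below

Put $\ell=2000$ and $k=\ell^2/2$. For $n$ divisible by $2\ell$, let
$$X=\Big\{\tfrac n{2\ell}(i,j):1\le i,j\le\ell\Big\}\subset B_n .$$
This set has $2k$ points.

In (∗), the probability that $\langle\varphi_x\rangle_D^\eta<m^*/2$ tends to $0$ as $n\to\infty$, uniformly in $\gamma$ and $x\in X$. Otherwise we could condition on this event along a subsequence and translate $x$ to the origin. The hypotheses of Lemma 9 would still hold, but its conclusion would fail.

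Apply Griffiths' inequalities inside $D$, and note that $\mathbb E\big[\prod_{x\in X}\varphi_x\mid\omega\big]\ge0$ outside $\mathcal C_n$. With (F2), this gives, for large $n$,
$$\Big\langle\prod_{x\in X}\varphi_x\Big\rangle^0_{B_{6n}}\ge\tfrac12\,(m^*/2)^{2k}\,\pi_n .$$
By (F3), $\langle\varphi_x\varphi_y\rangle^0_{B_{6n}}=\mathbb E[a_xa_y;\,x\leftrightarrow y]\le C\,P_{B_{6n}}(x\leftrightarrow y)$. So Lemma 5(a) provides distinct $x,y\in X$ with
$$q:=P_{B_{6n}}(x\leftrightarrow y)\ge c\,\pi_n^{1/k},$$
where $c>0$ does not depend on $n$.

Put $v=y-x$, so that $n/(2\ell)\le|v|\le n$, and let $v^\perp$ be its rotation by $\pi/2$. Let $j=\lceil30n/|v|\rceil\le60\ell$. Walk around the square with corners $j(\pm v\pm v^\perp)$ in $8j\le480\ell$ steps of the form $\pm v$ or $\pm v^\perp$. Every site $z$ visited has $30n\le|z|\le44n$, so $B_{7n}(z)\subset R_{10n}$.

By (F2) and the lattice symmetries, $z$ is connected inside $B_{7n}(z)$ to the next site with $P_{R_{10n}}$-probability at least $q$. If all these connections occur, they form a closed walk that winds once around the origin, so $\mathcal C_{10n}$ holds. By (F1),
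$$\pi_{10n}\ge q^{480\ell}\ge c'\pi_n^{960/\ell}\ge c'\sqrt{\pi_n}.$$

Fix a large multiple $n_0$ of $2\ell$, and put $\mathcal N=\{10^in_0:i\ge0\}$. By induction,
$$\pi_n\ge\kappa:=\min(\pi_{n_0},c'^2)>0\qquad(n\in\mathcal N).\tag{13}$$

### Step 2: long open paths have high probability

Let $\mathcal E_{r,n}$ be the event that no open path in $B_{2n}$ joins $B_r$ to the inner boundary of $B_{2n}$. By (F2) and (13), for $n\in\mathcal N$,
$$\kappa\,P_{B_{6n}}(\mathcal E_{r,n})\le P_{B_{6n}}(\mathcal E_{r,n}\cap\mathcal C_n).$$

On $\mathcal E_{r,n}\cap\mathcal C_n$, no cluster meeting $B_r$ meets $\gamma$. So, given $(a,\omega)$, we have $\sigma\sum_{x\in B_r}\varphi_x\le0$ with probability at least $1/2$. By (∗) and Lemma 9, for fixed $r$,
$$\limsup_{n\in\mathcal N}P_{B_{6n}}(\mathcal E_{r,n})\le\frac2\kappa\,\mu^+\Big(\sum_{x\in B_r}\varphi_x\le0\Big).$$
The right side tends to $0$ as $r\to\infty$, because $\mu^+$ is tail trivial and $m^*>0$. Since $\mathcal E_{r,n}$ decreases in $r$,
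$$P_{B_{6n}}(\mathcal E_{\epsilon n,n})\to0\quad\text{along }\mathcal N,\text{ for every }\epsilon\in(0,1).\tag{14}$$

### Step 3: a finite-size criterion

Let $\delta>0$ be a small absolute constant. Choose $L$ with $(1-\kappa)^L<\delta$. For large $n\in\mathcal N$, put $r=10^{-L-1}n$. Applying (F2) and (13) to the disjoint annuli $R_r,R_{10r},\dots,R_{n/100}$ gives
$$P_{B_{6n}}(\text{an open circuit in }B_{n/10}\text{ surrounds }B_r)>1-\delta.\tag{15}$$

Cover the inner boundary of $B_{2n}$ by $N$ balls $B_r(v)$ centred on it, with $N$ independent of $n$. By (F1),
$$\prod_vP_{B_{6n}}\big(B_r\not\leftrightarrow B_r(v)\big)\le P_{B_{6n}}(\mathcal E_{r,n}).$$
By (14), we can therefore fix $n$ and a site $v$ with $2n-1\le|v|\le2n$ such that
$$P_{B_{6n}}\big(B_r\leftrightarrow B_r(v)\big)>1-\delta.\tag{16}$$

The probabilities in (15) and (16) are continuous in $\beta$. So both inequalities hold at some $\beta'\in(0,\beta)$. From now on we work at $\beta'$.

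Call a site $z$ of the square lattice $\mathcal L=\mathbb Zv+\mathbb Zv^\perp$ *good* if the event in (15) and the four rotations of the event in (16), all translated by $z$, occur inside $B_{6n}(z)$. By (F2), any $m$ sites whose balls $B_{6n}(z)\subset\Lambda$ are disjoint are all bad with $P_\Lambda$-probability at most $(5\delta)^m$. Each of these balls meets fewer than $200$ others.

For $\delta$ small enough, the usual Peierls argument applies. For every $z\in\mathcal L$ and all large $\Lambda$, a path of good sites joins $0$ to $z$ with probability at least $1/2$.

For adjacent good sites $z'$ and $z''$, an open path from $B_r(z')$ to $B_r(z'')$ must meet the circuits around both. Hence $P_\Lambda\big(B_n\leftrightarrow B_n(z)\big)\ge1/2$. By (F3), $\mathbb E[a_xa_y\mid\omega]\ge c>0$ whenever $x\ne y$ are connected. Letting $\Lambda\uparrow\mathbb Z^2$, we obtain
$$\sum_{x\in B_n}\ \sum_{y\in B_n(z)}\mu^0_{\beta'}(\varphi_x\varphi_y)\ge c/2\qquad\text{for all distant }z\in\mathcal L .$$

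If $m^*(\beta')$ were zero, then $\mu^0_{\beta'}=\mu^+_{\beta'}$ would be tail trivial with mean zero, and this sum would tend to $0$ as $z\to\infty$. Hence $m^*(\beta')>0$.

This proves $m^*(\beta_c)=0$, and Lemma 6(c) gives $|\mathcal G(\beta_c)|=1$. Theorem 2 is proved. ∎
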